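# A finitely axiomatizable ω-categorical theory without the strict order property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Macpherson conjectured in 1991 that every finitely axiomatizable ω-categorical theory with infinite models has the strict order property. We refute this with four axioms on one binary relation. The resulting theory is supersimple of SU-rank 1, which also settles the question, recorded by Lippel, of whether such a theory can be simple. We give counterexamples in the pure language of groups and determine which generic systems of bilinear forms over a finite field are finitely axiomatizable. We also show that every totally categorical structure is a reduct of a finitely axiomatizable, ω-categorical, supersimple one.

## 1. Introduction

A theory has the *strict order property* if, in some model, a formula defines a preorder on tuples with an infinite strictly increasing chain. The familiar finitely axiomatizable ω-categorical theories, such as dense linear orders and atomless Boolean algebras, have this property. Simple theories do not.

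**Conjecture** (Macpherson [13]). *Every complete, finitely axiomatizable, ω-categorical theory with infinite models has the strict order property.*

### Previous results

- Zilber [18] proved that no totally categorical theory is finitely axiomatizable. Cherlin, Harrington and Lachlan [7] extended this to ω-stable ω-categorical theories by proving them pseudofinite. The smoothly approximable structures [8], which include symplectic spaces over finite fields, are also pseudofinite.
- Macpherson [13] proved the conjecture for theories with trivial algebraic closure.
- Djordjević [10] refuted a stronger variant of the conjecture.
- Lippel [12] proved that a finitely axiomatizable ω-categorical theory is not simple if it has a sufficiently well-behaved definable set satisfying the "Mazoyer hypothesis". He recorded as open whether a simple example exists.
- Macpherson and Tent [14] proved that certain nilpotent groups $D(n)$, $n\ge2$, are not pseudofinite. These groups are ω-categorical (Apps [2]) and supersimple of SU-rank 1 (Baudisch [4]). So some sentence of their theory has no finite model. The known axiomatization of that theory, however, is an infinite scheme.

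### New results

For a vertex $x$ of a directed graph, with loops allowed, put $x^+=\{y:x\to y\}$ and $x^-=\{y:y\to x\}$. Call $x$ *isolated* if both sets are empty. Consider the following axioms.

- **(A1)** There is an edge.
- **(A2)** If $x^+=y^+$ and $x^-=y^-$, then $x=y$.
- **(A3)** For all $x,y$ there is $z$ with $z^+=x^+\triangle y^+$ and $z^-=x^-\triangle y^-$.
- **(A4)** If $x^+=y^-$, then $x$ and $y$ are isolated.

**Theorem 1.** *Axioms (A1)–(A4) axiomatize a complete ω-categorical theory with infinite models, which is supersimple of SU-rank 1. Hence Macpherson's conjecture is false.*

Next let $p$ be an odd prime. Let $\gamma_{p,n}$ say that $G$ is a group of exponent $p$ and nilpotency class exactly 2 whose centre $Z$ has order $p^n$. Following [14, 16], let $\sigma_k$ be the sentence:

> for all $g_1,\dots,g_k$ linearly independent modulo $Z$ and all $h_1,\dots,h_k\in Z$, there is $x$ with $[g_j,x]=h_j$ for all $j$.

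The group $D(n)$ is countable and satisfies $\gamma_{p,n}$ and every $\sigma_k$; see [14, §2].

**Theorem 2.** *For $n\ge2$, the sentence $\gamma_{p,n}\wedge\sigma_1\wedge\dots\wedge\sigma_n$ axiomatizes the complete theory of $D(n)$ in the language of groups. The conjunct $\sigma_n$ cannot be omitted.*

Both theorems follow from a dichotomy for systems of vector spaces linked by bilinear forms. The terms are defined in §2.

**Theorem 3.** *Let $F$ be a finite field and $\Gamma$ a connected shape. The theory of $\Gamma$-spaces over $F$ has an ω-categorical supersimple model completion in which every sort has SU-rank 1. This model completion is finitely axiomatizable with exactly three exceptions: a pure vector space, a symplectic space, and a dual pair of spaces. The exceptions are pseudofinite.*

Our last theorem contrasts with Zilber's.

**Theorem 4.** *Let $M$ be the countable model of a totally categorical theory. There is a structure $M^+$ in a finite language, on the same universe, such that every relation of $M$ is $\emptyset$-definable in $M^+$, and $\mathrm{Th}(M^+)$ is finitely axiomatizable, ω-categorical and supersimple of finite SU-rank.*

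### Method

Our proof resembles in outline, and borrows terminology from, the strategy by which Darnière and Junker [9] finitely axiomatized the model completions of locally finite amalgamable varieties of co-Heyting algebras. Carai and Ghilardi [5] later applied it to Brouwerian semilattices. It has three steps:

1. Factor finite extensions into minimal ones.
2. Classify the minimal extensions by *signatures*.
3. Find finitely many axioms that force every signature to be realized.

In [9] a signature involves at most three elements, and the density and splitting axioms realize it by means of the lattice order. Our signatures have unbounded size, and there is no order. Instead, the linear parts of the realized signatures form a vector space. By duality, a failure to realize all of them is witnessed by a tuple of bounded length, so one axiom excludes it.

The dimension count in Proposition 2.4 is a linear version of the counting argument of Macpherson and Tent [14]. Sections 2–4 use only textbook model theory, for which see [17]. Section 5 also uses the structure theory of totally categorical theories.

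## 2. Minimal extensions and the splitting axiom

Fix a finite field $F$. A *shape* $\Gamma$ consists of a finite nonempty set $I$ of vertices, a finite set $E$ of arrows with source and target maps $s,t:E\to I$, and an involution $e\mapsto\bar e$ of $E$ with $s(\bar e)=t(e)$. We allow $e=\bar e$. We assume that the underlying graph is connected. Put $E_i=\{e:t(e)=i\}$ and $\deg i=|E_i|$.

A *$\Gamma$-space* $V$ is a family of $F$-vector spaces $V_i$ $(i\in I)$ with bilinear maps $\beta_e:V_{s(e)}\times V_{t(e)}\to F$ such that

$$\beta_{\bar e}(y,x)=-\beta_e(x,y),\qquad\text{and}\qquad \beta_e(x,x)=0\ \text{ if } e=\bar e. \tag{1}$$

Two examples with a single vertex will be used.

- $\Gamma_\circ$ has two arrows $e\ne\bar e$. A $\Gamma_\circ$-space is a vector space with one arbitrary bilinear form.
- $\Gamma_n$ has $n$ arrows, all fixed by the involution. A $\Gamma_n$-space is a vector space with $n$ alternating forms.

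The language has a sort for each vertex, the vector space operations on each sort, and a binary relation "$\beta_e(x,y)=c$" for each $e\in E$ and $c\in F$. The $\Gamma$-spaces are the models of a finite universal theory $T_\Gamma$. Substructures are arbitrary families of subspaces, so finitely generated substructures are finite.

Consider two further sentences.

- **(N)** Every $V_i$ is nonzero.
- **(S)** (*Splitting.*) For every $i$ and every nonzero $(u_e)\in\bigoplus_{e\in E_i}V_{s(e)}$, there is $x\in V_i$ with $\sum_{e\in E_i}\beta_e(u_e,x)\ne0$.

Thus (S) asserts the injectivity of the linear maps

$$\Phi_i:\bigoplus_{e\in E_i}V_{s(e)}\to V_i^*,\qquad (u_e)\mapsto\sum_e\beta_e(u_e,\cdot\,).$$

Let $T_\Gamma^*$ consist of $T_\Gamma$, (S), and the scheme saying that every sort is infinite.

### Signatures

For each vertex $i$, choose a set $\Lambda_i$ containing exactly one arrow from each pair $\{e,\bar e\}$ with $e\ne\bar e$ and $s(e)=t(e)=i$. A *signature* over a finite $\Gamma$-space $A$ is a triple $(i,f,d)$, where

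$$i\in I,\qquad f=(f_e)_{e\in E_i}\ \text{ with } f_e\in A_{s(e)}^*,\qquad d\in F^{\Lambda_i}.$$

If $A\subseteq V$ and $x\in V_i\setminus A_i$, the signature of $x$ over $A$ is given by

$$f_e(a)=\beta_e(a,x),\qquad d=d(x):=(\beta_e(x,x))_{e\in\Lambda_i}.$$

Write $A\langle x\rangle$ for the substructure obtained by replacing $A_i$ with $A_i\oplus Fx$. These are exactly the minimal proper extensions of $A$, and every finite extension is a tower of them.

**Lemma 2.1.** *The signature of $x$ determines $(A\langle x\rangle,x)$ up to isomorphism over $A$. Every signature over $A$ occurs in some extension.*

*Proof.* The forms on $A\langle x\rangle$ are determined by their restrictions to $A$ and by the values $\beta_e(a,x)$, $\beta_e(x,a)$ and $\beta_e(x,x)$, whenever the sorts match. By (1), the first value is $f_e(a)$ and the second is $-f_{\bar e}(a)$. The third is $0$, $d_e$ or $-d_{\bar e}$, according as $e=\bar e$, $e\in\Lambda_i$ or $\bar e\in\Lambda_i$. Conversely, for any signature these prescriptions extend bilinearly to forms satisfying (1). ∎

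**Proposition 2.2** (Embedding theorem). *Let $V\models T_\Gamma^*$ and let $A\subseteq V$ be a finite substructure. Every signature over $A$ is realized in $V$. Hence every finite extension of $A$ embeds in $V$ over $A$.*

*Proof.* **Step 1: the linear part.** Let $B\subseteq V$ be any finite substructure, let $i\in I$, and let $g_e\in B_{s(e)}^*$ for $e\in E_i$. We claim that some $x\in V_i\setminus B_i$ satisfies $\beta_e(b,x)=g_e(b)$ for all $e\in E_i$ and $b\in B_{s(e)}$.

Put $U=\bigoplus_{e\in E_i}B_{s(e)}$ and consider the linear map

$$\rho:V_i\to U^*,\qquad \rho(x)(u)=\sum_e\beta_e(u_e,x).$$

The space $U$ is finite-dimensional. If $\rho$ were not onto, some nonzero $u\in U$ would be annihilated by its whole image, contradicting (S). So $\rho$ is onto. Its fibres are infinite, since $V_i$ is infinite and $U^*$ is finite. Choose $x\notin B_i$ in the fibre over the functional $u\mapsto\sum_e g_e(u_e)$. This proves the claim.

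**Step 2: the diagonal part.** Let $(i,f,d)$ be a signature over $A$. Applying Step 1 repeatedly with zero functionals, choose vectors $y_c\in V_i$, one for each $c\in F^{\Lambda_i}$, that are linearly independent over $A_i$ and satisfy

$$\beta_e(a,y_c)=0\qquad(e\in E_i,\ a\in A_{s(e)}).$$

Let $B$ be generated by $A$ and all the $y_c$. Extend each $f_e$ to $g_e\in B_{s(e)}^*$. There is nothing to do if $s(e)\ne i$. If $s(e)=i$, put

$$g_e(y_c)=\begin{cases}c_e-\beta_e(y_c,y_c)&\text{if } e\in\Lambda_i,\\ 0&\text{otherwise.}\end{cases}$$

Let $x\notin B_i$ be given by Step 1. For $e\in\Lambda_i$ we have $\beta_e(x,y_c)=-g_{\bar e}(y_c)=0$. Therefore

$$\beta_e(x+y_c,x+y_c)=\beta_e(x,x)+g_e(y_c)+\beta_e(y_c,y_c)=\beta_e(x,x)+c_e.$$

Take $c=d-d(x)$. Then $x+y_c\notin A_i$, and its signature over $A$ is $(i,f,d)$.

The last assertion follows from Lemma 2.1 by induction along a tower of minimal extensions. ∎

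**Corollary 2.3.** *$T_\Gamma^*$ is consistent, complete and ω-categorical. It eliminates quantifiers and is the model completion of $T_\Gamma$.*

*Proof.* Let $A$ be a finite $\Gamma$-space and $(u_e)_{e\in E_i}$ a nonzero tuple from $A$. There are functionals $f_e$ with $\sum_e f_e(u_e)=1$. By Lemma 2.1, this instance of (S) has a witness in a finite extension of $A$.

Build a countable chain of finite extensions that treats every such tuple and enlarges every sort infinitely often. Its union is a model of $T_\Gamma^*$ containing $A$. By compactness, every $\Gamma$-space embeds in a model of $T_\Gamma^*$.

By Proposition 2.2, the isomorphisms between finite substructures of two models form a back-and-forth system. It is nonempty, as it contains the isomorphism between the zero substructures. This gives completeness, ω-categoricity and quantifier elimination. ∎

**Proposition 2.4.** *If some vertex has degree at least 2, then $T_\Gamma$, (N) and (S) axiomatize $T_\Gamma^*$. Otherwise $T_\Gamma^*$ is pseudofinite, and so is not finitely axiomatizable.*

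*Proof.* Let $V$ be a $\Gamma$-space satisfying (N) and (S), and put $n_i=\dim V_i$. Whenever $n_i$ is finite, injectivity of $\Phi_i$ gives

$$\sum_{e\in E_i}n_{s(e)}\le n_i. \tag{2}$$

Suppose that some $n_i$ is finite. By (2) and connectedness, all are finite. Applying (2) at both ends of an arrow gives $n_{s(e)}=n_{t(e)}$, so all $n_i$ equal one integer $n\ge1$. Now (2) reads $(\deg i)\,n\le n$, so every degree is at most 1. This proves the first assertion.

If every degree is at most 1, connectedness leaves three shapes: one vertex without arrows, $\Gamma_1$, and two vertices joined by one pair $\{e,\bar e\}$. The models of $T_\Gamma+\mathrm{(S)}$ are then vector spaces, nondegenerate symplectic spaces, and nondegenerate dual pairs, respectively. In each case there are finite models with all sorts arbitrarily large. ∎

## 3. Supersimplicity

Work in a monster model of a complete theory, allowing imaginary sorts. Call a definable set $X$ *thin* if there are no formula $\varphi(x,y)$, integer $k$ and tuples $b_j$ $(j<\omega)$ such that the formulas $\varphi(x,b_j)$ define infinite subsets of $X$ and any $k$ of them are inconsistent. This is the usual condition that $X$ has $D$-rank at most 1. We include a proof of the standard facts that we need.

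**Lemma 3.1.**

(a) *Finite sets and finite unions of thin sets are thin. If $X$ is thin, and $C\subseteq Y\times X$ is a definable relation that projects onto $Y$ and has finite fibres in both directions, then $Y$ is thin.*

(b) *Suppose that for every element $a$ of a home sort there are imaginaries $a_1,\dots,a_n$, with $n\le r$, such that $a\in\operatorname{acl}(a_1,\dots,a_n)$ and each $a_l$ lies in a thin set definable over $a_{<l}$. Then the theory is supersimple, and each home sort has SU-rank at most $r$.*

*Proof.* (a) The first assertion follows from the pigeonhole principle. For the second, compactness bounds the fibres of $C$ by some $m$. Suppose that $(Y_j)$ is a uniformly definable, $k$-inconsistent family of infinite subsets of $Y$. The images $C[Y_j]\subseteq X$ are infinite and uniformly definable. Each point of $X$ lies in at most $m(k-1)$ of them, contradicting thinness.

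(b) We use three facts that hold in any theory, for $A\subseteq B$.

1. If $b\in\operatorname{acl}(A)$, then $\operatorname{tp}(b/B)$ does not divide over $A$.
2. If $b$ lies in an $A$-definable thin set and $\operatorname{tp}(b/B)$ divides over $A$, then $b\in\operatorname{acl}(B)$. Indeed, the intersection of a dividing formula with the thin set must be finite.
3. If $\operatorname{tp}(b/B)$ does not divide over $A$, and $\operatorname{tp}(b'/Bb)$ does not divide over $Ab$, then $\operatorname{tp}(bb'/B)$ does not divide over $A$; see [17, §7.1].

Let $A_0\subseteq\dots\subseteq A_m$ be such that $\operatorname{tp}(a/A_{j+1})$ divides over $A_j$ for all $j<m$. Then $\operatorname{tp}(a_1\dots a_na/A_{j+1})$ also divides over $A_j$. By facts 1 and 3, for each $j$ there is $l$ such that $\operatorname{tp}(a_l/A_{j+1}a_{<l})$ divides over $A_ja_{<l}$. By facts 1 and 2,

$$a_l\in\operatorname{acl}(A_{j+1}a_{<l})\setminus\operatorname{acl}(A_ja_{<l}).$$

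For a given $l$ this holds for at most one $j$. Hence $m\le n\le r$.

Concatenating the sequences $(a_l)$ gives a finite bound for every finite tuple in place of $a$. Thus there are no infinite dividing chains, and the theory is supersimple. Forking then equals dividing, and the bound $m\le r$ is the stated bound on SU-rank. ∎

**Proposition 3.2.** *Every sort of $T_\Gamma^*$ is thin.*

*Proof.* Suppose that the formulas $\varphi(x,b_j)$ define infinite subsets of the sort $i$ and are $k$-inconsistent. By Ramsey's theorem and compactness, we may assume that $(b_j)_{j<\omega}$ is indiscernible. Adding values of terms, we may assume that $b_j$ enumerates a finite substructure $B^j$. Let $\theta_j:B^0\to B^j$ be the isomorphism $b_0\mapsto b_j$.

We claim that, for $v_0,\dots,v_m$ in one sort of $B^0$,

$$\sum_{j\le m}\theta_j(v_j)=0\quad\Longrightarrow\quad\sum_{j\le m}v_j=0. \tag{3}$$

This is clear for $m=0$. For $m>0$, indiscernibility lets us replace $\theta_m$ by $\theta_{m+1}$ in the hypothesis. Subtracting gives $\theta_m(v_m)=\theta_{m+1}(v_m)$. By indiscernibility again, $\theta_m(v_m)=\theta_{m-1}(v_m)$. We can therefore absorb $v_m$ into $v_{m-1}$ and apply induction.

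Let $B=B^0+\dots+B^{k-1}$. By (3), there is a map $\pi:B\to B^0$, linear on each sort, with $\pi\theta_j=\mathrm{id}$ for all $j<k$.

Choose $a\notin B^0$ satisfying $\varphi(a,b_0)$, and let $(i,f,d)$ be its signature over $B^0$. By Proposition 2.2, some $a'\notin B$ has signature $(i,(f_e\pi)_e,d)$ over $B$. By Lemma 2.1, each $\theta_j$ with $j<k$ extends to an isomorphism $B^0\langle a\rangle\to B^j\langle a'\rangle$ sending $a$ to $a'$. Quantifier elimination gives $\varphi(a',b_j)$ for all $j<k$, a contradiction. ∎

**Proof of Theorem 3.** Combine Corollary 2.3, Propositions 2.4 and 3.2, and Lemma 3.1(b) with $r=1$ and $a_1=a$. ∎

## 4. The directed graph and the groups

**Proof of Theorem 1.** Let $M$ satisfy (A1)–(A4). Regard $\mathcal P(M)\times\mathcal P(M)$ as an $\mathbb F_2$-space under symmetric difference. By (A2), the map $x\mapsto(x^+,x^-)$ is injective. By (A3), its image is a subspace. This gives $M$ a $\emptyset$-definable vector space structure whose zero is the only isolated vertex.

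The characteristic function $\beta$ of the edge relation is bilinear, so $M$ is a $\Gamma_\circ$-space over $\mathbb F_2$. Axiom (A1) gives (N). For this shape, (S) says:

$$\text{if }\ \beta(u,x)=\beta(x,v)\ \text{ for all } x,\ \text{ then }\ u=v=0.$$

This is (A4).

Conversely, take a $\Gamma_\circ$-space over $\mathbb F_2$ satisfying (N) and (S), and put $x\to y$ when $\beta(x,y)=1$. Bilinearity gives (A3), with $z=x+y$. Axiom (S) gives (A4). It also shows that $\beta(u,\cdot)\ne0$ for $u\neq0$, which yields (A2) and, with (N), yields (A1).

These translations are mutually inverse. The vertex of $\Gamma_\circ$ has degree 2, so by Proposition 2.4 the theory (A1)–(A4) is interdefinable with $T^*_{\Gamma_\circ}$. Now apply Theorem 3. ∎

**An explicit model.** Take as vertices the finite subsets of $\mathbb Q$, and put

$$x\to y\iff |\{(q,r)\in x\times y:q<r\}|\text{ is odd}.$$

This is a nonzero bilinear form with respect to symmetric difference. To check (S), suppose $x^+=y^-$. Testing on singletons gives

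$$|\{q\in x:q<r\}|\equiv|\{q\in y:q>r\}|\pmod 2\qquad\text{for all } r\in\mathbb Q.$$

If $r\in x$, moving $r$ slightly to the right changes the left side by one and leaves the right side unchanged. If $r\in y$, moving $r$ slightly to the left changes only the right side, again by one. Hence $x=y=\emptyset$. This is therefore the unique countable model of (A1)–(A4).

**Proof of Theorem 2.** Put $W=\mathbb F_p^n$, with standard basis $c_1,\dots,c_n$. View a $\Gamma_n$-space $V$ over $\mathbb F_p$ as a space with an alternating map $\beta=(\beta_1,\dots,\beta_n):V\times V\to W$. Let $G(V)$ be the set $V\times W$ with multiplication

$$(v,w)(v',w')=\bigl(v+v',\ w+w'+\tfrac12\beta(v,v')\bigr).$$

This is a group of exponent $p$, and $[(v,w),(v',w')]=(0,\beta(v,v'))$.

Every $G\models\gamma_{p,n}$ has this form, by Baer's construction [3]. Indeed, $x\oplus y=xy[x,y]^{-1/2}$ makes $G$ an $\mathbb F_p$-space in which $Z$ is a subspace and $xy=x\oplus y\oplus\frac12[x,y]$. Identify $Z$ with $W$ and choose a linear complement. Then $G\cong G(V)$, where $V=G/Z$ and $\beta$ is the commutator map.

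Suppose that $G$ also satisfies $\sigma_1,\dots,\sigma_n$. Since $G$ is nonabelian, $V$ satisfies (N). To check (S), let $u_1,\dots,u_n\in V$ with $u_l\ne0$. Choose a basis $g_1=u_l,g_2,\dots,g_k$ of their span, so that $k\le n$. By $\sigma_k$, there is $x$ with $\beta(g_1,x)=c_l$ and $\beta(g_j,x)=0$ for $j>1$. For $m\ne l$, the functional $\beta_m(\cdot,x)$ vanishes on the span. Hence $\sum_m\beta_m(u_m,x)=1$, as required.

As $n\ge2$, Proposition 2.4 gives $V\models T^*_{\Gamma_n}$. So our sentence has no finite models and, by Corollary 2.3, at most one countable model up to isomorphism. It holds in $D(n)$, and therefore axiomatizes $\mathrm{Th}(D(n))$.

It remains to show that $\sigma_n$ is needed. Let $V\models T^*_{\Gamma_n}$. By Proposition 2.2, choose linearly independent $u_1,\dots,u_n$ with $\beta(u_l,u_m)=0$ for all $l,m$. Put

$$\lambda=\sum_l\beta_l(u_l,\cdot\,),\qquad H=\ker\lambda.$$

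Then $H$ contains all the $u_l$, so it fails (S).

Let $g_1,\dots,g_k\in H$ be linearly independent, with $k<n$. The tuple $(u_1,\dots,u_n)$ does not belong to $\langle g_1,\dots,g_k\rangle^n$. By (S) in $V$, the functional $\lambda$ and the $kn$ functionals $\beta_l(g_j,\cdot)$ are therefore linearly independent. The latter remain independent on $H$, so the map

$$H\to W^k,\qquad x\mapsto(\beta(g_j,x))_{j\le k}$$

is onto. The case $k=1$ shows that $G(H)$ has centre $0\times W$. Thus $G(H)$ satisfies $\gamma_{p,n}$ and $\sigma_1,\dots,\sigma_{n-1}$. It fails $\sigma_n$, since otherwise $H$ would satisfy (S). ∎

## 5. Totally categorical structures

We use the following published results about a totally categorical structure $M$. A general reference is [15].

- **(F1)** (Hrushovski [11], extending Ahlbrandt and Ziegler [1].) $M$ is interdefinable with a structure in a finite language whose theory is axiomatized by one sentence together with the scheme of infinity.
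- **(F2)** (Cherlin, Mills, Zilber; see [7, Theorem 2.1].) Let $P$ be a countable, ω-categorical, strongly minimal structure with primitive automorphism group. Then $\operatorname{Aut}(P)=\operatorname{Sym}(P)$, or $P$ is the affine or projective space of a vector space $U$ over a finite field. In the latter cases $\operatorname{Aut}(P)$ lies between $\mathrm{AGL}(U)$ and $\mathrm{A\Gamma L}(U)$, or between $\mathrm{PGL}(U)$ and $\mathrm{P\Gamma L}(U)$, respectively.
- **(F3)** (Coordinatization [7].) $M$ has finite Morley rank. If $A\subseteq M^{\rm eq}$ is finite and $a\notin\operatorname{acl}(A)$, then some $b\in\operatorname{acl}^{\rm eq}(Aa)$ has Morley rank 1 over $A$.
- **(F4)** (Unidimensionality of uncountably categorical theories.) Any two strongly minimal sets in $M^{\rm eq}$ have cofinite subsets in a finite-to-finite correspondence that is definable with parameters.

A $\emptyset$-definable set $D$ is *stably embedded* if every subset of every $D^m$ that is definable with parameters is definable with parameters from $D$. In a stable theory this is automatic. The next lemma is the well-known ω-categorical form of a criterion in the appendix of [6].

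**Lemma 5.1.** *Let $N$ be countable and ω-categorical, and let $D$ be $\emptyset$-definable in $N^{\rm eq}$. Then $D$ is stably embedded if and only if every automorphism of the induced structure on $D$ lifts to $N$.*

*Proof.* Suppose that $D$ is stably embedded, and let $a$ be a finite tuple. The group $\operatorname{Aut}(N/a)$ has finitely many double cosets in $\operatorname{Aut}(N)$, and hence finitely many overgroups. So the $a$-definable subsets of powers of $D$ have only finitely many distinct stabilizers. By stable embeddedness, there is a finite $D_0\subseteq D$ such that $\operatorname{Aut}(N/D_0)$ preserves all these subsets. Consequently $\operatorname{tp}(a/D_0)\vdash\operatorname{tp}(a/D)$.

Let $h$ be an automorphism of $D$, suppose that $h\cup\{a\mapsto a'\}$ is elementary, and let $b\in N$. Choose $D_0$ as above for $ab$. By ω-saturation, choose $b'$ with $D_0ab\equiv h(D_0)a'b'$. Then $h\cup\{ab\mapsto a'b'\}$ is elementary. Back-and-forth now lifts $h$.

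Conversely, suppose that all automorphisms lift. A definable $X\subseteq D^m$ then has only countably many images under $\operatorname{Aut}(D)$. Its stabilizer is a closed subgroup of countable index, so it is open by Baire's theorem. Thus $X$ is invariant over a finite subset of $D$. By Ryll-Nardzewski's theorem it is definable over that subset. ∎

**Proof of Theorem 4.** We may name finitely many imaginaries of $M$ by adding predicates for the corresponding equivalence classes. This preserves total categoricity. We use throughout that invariant relations are $\emptyset$-definable.

**Step 1: a set on which to put the forms.** After naming finitely many imaginaries, we find an infinite $\emptyset$-definable $D\subseteq M^{\rm eq}$ such that one of the following holds:

- (i) $\operatorname{Aut}(M)$ induces $\operatorname{Sym}(D)$ on $D$;
- (ii) $D$ is a $\emptyset$-definable vector space over a finite field $F$, and $\operatorname{Aut}(M)$ induces $\mathrm{GL}(D)$.

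Name the parameters of a strongly minimal set, remove its finitely many algebraic points, and factor out interalgebraicity. The result $P$ is strongly minimal, and $\operatorname{Aut}(M)$ acts 2-transitively on it. By Lemma 5.1, the induced group is the full automorphism group of the induced structure. Apply (F2). In the symmetric case take $D=P$.

In the affine case, name every point of one line and take one of these points as origin. The line becomes a one-dimensional subspace $A\subseteq U$. A semilinear map fixing $A$ pointwise is linear, so the induced group is now

$$K=\{g\in\mathrm{GL}(U):g|_A=\mathrm{id}\}.$$

Take $D=U/A$, on which $K$ induces $\mathrm{GL}(U/A)$.

In the projective case, name every point of the projective line of a two-dimensional subspace $A\subseteq U$. A semilinear map fixing these points is linear and acts on $A$ as a scalar. So the induced group is again identified with $K$, defined by the same formula. Fix $0\ne a\in A$. The map $v\mapsto(Fv,F(v+a))$ is a $K$-equivariant injection of $U\setminus A$ into $P^2$. Factoring by congruence modulo $A$ and adjoining a zero interprets $D=U/A$, and (ii) holds.

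In all cases $D$ is stably embedded, and hence strongly minimal by (i) or (ii).

**Step 2: the expansion and its axiom.** By (F1), we may assume that $M$ has a finite language $L$ and is axiomatized by a sentence $\chi$ and the scheme of infinity. Write $D=X/{\sim}$, where $X\subseteq M^k$ and $\sim$ are defined by $L$-formulas.

In case (i), put $F=\mathbb F_2$ and give $D$ any $F$-vector space structure. In both cases, choose two alternating forms that make $D$ the countable model $D^+$ of $T^*_{\Gamma_2}$. Let $M^+$ be $M$ with relation symbols for the pullbacks to $X$ of the relations of $D^+$ and of the graphs of its operations.

Let $\chi^+$ be the conjunction of the following statements:

- $\chi$ holds, and $\sim$ is an equivalence relation on $X$;
- the new symbols are the pullbacks of a $\Gamma_2$-space structure on $X/{\sim}$ satisfying (N) and (S);
- in case (ii), its vector space operations are those defined by the given $L$-formulas.

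Clearly $M^+\models\chi^+$. Let $N^+$ be a finite or countable model of $\chi^+$. By Proposition 2.4, its set $X/{\sim}$ is infinite. Hence its $L$-reduct is a countably infinite model of $\chi$, and we may identify that reduct with $M$.

The two $\Gamma_2$-structures on $D$ are isomorphic by Corollary 2.3. An isomorphism between them is a permutation of $D$, which in case (ii) lies in $\mathrm{GL}(D)$. By Step 1 it lifts to an automorphism of $M$, and this lift is an isomorphism $N^+\to M^+$. So $\chi^+$ is complete and ω-categorical.

**Step 3: supersimplicity.** Every automorphism of $D^+$ lifts to $M$, and the lift preserves the new relations. Hence the structure induced by $M^+$ on $D$ is interdefinable with $D^+$. By Lemma 5.1, $D$ is stably embedded in $M^+$.

Pass to a monster model of $\chi^+$. Consider an infinite uniformly definable family of subsets of $D$. By ω-categoricity, it has an infinite subfamily whose parameters all have the same type. By stable embeddedness, this subfamily is uniformly definable in $D^+$. Proposition 3.2 therefore shows that $D$ is thin in the expanded theory.

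Every $L$-definable set of Morley rank 1 is a finite union of strongly minimal sets of the $L$-reduct. By (F4) and Lemma 3.1(a), it is thin in the expanded theory.

Finally, let $a$ be any element. Working in the $L$-reduct, use (F3) to choose successively $a_l\in\operatorname{acl}^{\rm eq}(a,a_{<l})$ of Morley rank 1 over $a_{<l}$, for as long as $a\notin\operatorname{acl}(a_{<l})$. Each $a_l$ forks with $a$ over $a_{<l}$, so the Morley rank of $a$ drops at every step. After $n\le\mathrm{RM}(M)$ steps we have $a\in\operatorname{acl}(a_1,\dots,a_n)$, and each $a_l$ lies in a thin set definable over $a_{<l}$. By Lemma 3.1(b), $\mathrm{Th}(M^+)$ is supersimple of SU-rank at most $\mathrm{RM}(M)$. ∎

## 6. What remains open

All our finitely axiomatizable examples have the independence property, by Step 1 of Proposition 2.2, and all are supersimple. We do not decide whether a finitely axiomatizable ω-categorical theory with infinite models can be stable. Nor do we decide whether it can be non-simple without having the strict order property.
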